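\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbf M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}

\begin{document}

\title[Realization of Locally Conical Cones]{Realization of Locally Conical Area-minimizing Cones in Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every area-minimizing cone with smooth link, of any dimension and codimension, is a tangent cone of a homologically area-minimizing integral cycle in a closed smooth Riemannian manifold. The same holds for cones with singular strata of any depth, provided that near each of its points the cone is diffeomorphic to a cone centered at that point. No calibration, strict stability or strict minimality is assumed.
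\end{abstract}

\keywords{Area-minimizing cone, tangent cone, homologically area-minimizing current, realization problem, stratified singularity}
\subjclass{Primary 49Q15, Secondary 53C42}

\maketitle

\section{Introduction}\label{s1}

Fix integers $1\le k<N$ and put $c=N-k$. By a \emph{cycle} we mean a locally integral current without boundary, and by a \emph{cone} a cycle in a Euclidean space that is invariant under dilations. A cone is \emph{regular} if its link in the unit sphere is a smooth closed submanifold with integer multiplicities. A $k$-cycle $S$ in a Riemannian manifold is \emph{area-minimizing} if
\begin{equation}\label{min}
\M(S\res A)\le \M\big((S+\partial P)\res A\big)
\end{equation}
for every compact set $A$ and every integral $(k+1)$-current $P$ supported in $A$. It is \emph{mass-minimizing} if normal currents $P$ are allowed as well. In a closed manifold these are the usual notions of homological minimality.

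Tangent cones of area-minimizing cycles are area-minimizing \cite[5.4.3]{F}. Y. Zhang \cite{Z18} asked for the converse:

\begin{quote}
$(\star)$ \emph{Does each area-minimizing cone occur as a tangent cone of a compact, homologically area-minimizing cycle in some Riemannian manifold?}
\end{quote}

N. Smale \cite{S99} realized the regular hypercones that are strictly stable and strictly minimizing. By gluing calibrations, Zhang realized further families in \cite{Z17}, and then all regular minimizing hypercones and all oriented cones satisfying Lawlor's criterion \cite{Law} in \cite{Z18}. Particular cones with singular links appear in the constructions of \cite{S00} and \cite{Liu24}. The closest result to ours is due to Z. Liu \cite[Theorem 3]{Liu26}. He glued metrics instead of calibrations and realized, in homology modulo $2$, every mod $2$ minimizing cone of the form $C_0\times\R^s$ with $C_0$ regular.

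We treat integer coefficients and the following much larger class.

\begin{defn}\label{lc}
A cycle $T$ in a smooth manifold is \emph{locally conical} if every point of $\spt T$ is the center of a smooth chart in which $T$ agrees with a cone.
\end{defn}

The charts need not respect any metric. This is a version for currents of the ``smooth local triviality with conical fibers'' of \cite{Zi}.

\begin{thm}\label{main}
Let $C\neq0$ be a locally conical area-minimizing $k$-dimensional cone in $\R^N$. Then there are a closed $N$-manifold $X$ with a smooth Riemannian metric, a homologically area-minimizing integral cycle $S$ in $X$, and an isometric copy of the Euclidean unit ball in $X$ on which $S=C$. In particular, $C$ can be realized to $(\star)$.

If $C$ is mass-minimizing, then $S$ is homologically mass-minimizing.
\end{thm}

\begin{rem}\label{ex}
Regular cones are locally conical, so $(\star)$ has an affirmative answer for \emph{all} cones with smooth link, in every codimension. The following cones are locally conical too, and hence are realized whenever they are minimizing:
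\begin{enumerate}
\item finite sums of oriented planes;
\item products of locally conical cones, such as $C_1\times\dots\times C_j\times\R^s$ with the $C_i$ regular;
\item cones carried by real determinantal or Pfaffian varieties.
\end{enumerate}
For (3), take a matrix of rank $j$ and write nearby matrices in blocks $B_{11},B_{12},B_{21},B_{22}$, with $B_{11}$ invertible of size $j$. Replacing $B_{22}$ by $B_{22}-B_{21}B_{11}^{-1}B_{12}$ gives a chart in which $\{\operatorname{rank}\le r\}$ is the product of an open set and $\{\operatorname{rank}\le r-j\}$. The same works for skew matrices. These varieties have arbitrarily many nested singular strata. Most of them are minimizing, modulo $2$ in the non-orientable cases \cite{KL,CJX,CJZ}; for that setting see Remark \ref{modp}.
\end{rem}

One ingredient of the proof needs no hypothesis on the structure of the singularities. Write $\sing S$ for the set of points of $\spt S$ near which $S$ is not a multiple of a smooth submanifold.

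\begin{thm}\label{close}
Let $S$ be an area-minimizing cycle in a smooth Riemannian manifold $M$, with $\sing S$ compact, and let $A\subset M$ be compact. Then a neighborhood of $A\cup\sing S$ embeds isometrically as an open subset of a closed smooth Riemannian manifold $X$, in such a way that $S$ extends to a homologically area-minimizing cycle in $X$. The singular set of the extension consists of two copies of $\sing S$.
\end{thm}

\begin{rem}
Thus every isolated singularity of an area-minimizing cycle occurs in a closed manifold, whatever its tangent cones are. We do not settle $(\star)$ for cones that fail to be locally conical; see Remark \ref{open}. Also, unlike \cite{Liu26}, we neither prescribe $X$ and the homology class nor prove that the minimizer is unique.
\end{rem}

As in \cite{S99,Z18}, the cone is closed up by doubling. The difficulty is that the singular set of $C$ may be unbounded, so that every cut crosses it. We therefore double one stratum at a time, and we place the cut at infinity. Around the lowest stratum we take an infinite horn that narrows at just the rate needed for it to become a tube of finite length. The area integrand, suitably written, extends smoothly over the end of the tube, and crossing this end costs nothing. The price is that the integrand degenerates there. This is repaired by a change that leaves the area of the cycle fixed and lowers no other area. That change plays the role of the stretching of normal directions in \cite{HL,Z17,Z18}.

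Degenerate integrands are set up in \S\ref{s2}, and the facts we need about locally conical cycles are proved in \S\ref{s3}. In \S\ref{s4} we prove Theorem \ref{close}, which reduces $(\star)$ to making the singular set compact and already settles regular cones. The doubling along a horn is carried out in \S\ref{s5}, and Theorem \ref{main} follows in \S\ref{s6}.

\section{Gauges and Walls}\label{s2}

Let $M$ be an $N$-manifold. Consider pairs $(\gamma,m)$, where $\gamma$ is a smooth positive semidefinite symmetric form on $T^*M$ and $m$ is a smooth positive density. A \emph{gauge} is a class of such pairs under the relation
\begin{equation}\label{equiv}
(\gamma,m)\sim(f^2\gamma,\,f^{-c}m),\qquad f>0\text{ smooth}.
\end{equation}
Gauges on open sets that agree on overlaps patch together. For a nonzero simple $k$-vector $\xi$, write $\iota_\xi m=\pm\eta_1\wedge\dots\wedge\eta_c$. The covectors $\eta_i$ span the annihilator of the plane of $\xi$. Set
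\begin{equation}\label{norm}
|\xi|=\det\big(\gamma(\eta_i,\eta_j)\big)^{1/2}.
\end{equation}
This depends only on the gauge. Integrating it over rectifiable $k$-currents defines a mass $\M$, and we say that $S$ \emph{minimizes} for the gauge if \eqref{min} holds for this mass.

A Riemannian metric $g$ has the gauge $(g^{-1},\mathrm{vol}_g)$, and then \eqref{norm} is the $g$-length of $\xi$. Conversely, every gauge with $\gamma$ positive definite comes from a unique smooth metric. Indeed, if $v$ is the volume density of $\gamma^{-1}$, then $(f^2\gamma)^{-1}$ has volume density $f^{-N}v$, which equals $f^{-c}m$ exactly when $f^k=v/m$.

A smooth vector field $V$ on an open set is \emph{tangent} to a cycle $S$ if $V\wedge S=0$ there, that is, if $V$ lies in the approximate tangent plane of $S$ almost everywhere. Tangent fields form a module over the smooth functions, and by the homotopy formula their flows preserve $S$. Let $\cT_p=\cT_p(S)\subset T_pM$ be the space of values at $p$ of tangent fields defined near $p$. It is all of $T_pM$ if $p\notin\spt S$. Call a gauge \emph{admissible} for $S$ if, at every $p$, the form $\gamma$ is positive definite on the annihilator of $\cT_p$.

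\begin{lem}\label{restore}
Suppose that $S$ minimizes for an admissible gauge, and that $\gamma$ is positive definite on a closed set $A$. Then $S$ is area-minimizing for a smooth Riemannian metric whose gauge agrees with the given one near $A$.
\end{lem}

\begin{proof}
Let $p$ be a point where $\gamma$ is degenerate, and choose tangent fields $V_i$ near $p$ whose values span $\cT_p$. A null covector of $\gamma+\sum V_i\otimes V_i$ at $p$ is $\gamma$-null and annihilates $\cT_p$, so it is zero. This form is therefore positive definite near $p$. The set of degenerate points is closed and disjoint from $A$. Using cutoff functions we obtain a locally finite family of tangent fields $V_\alpha$, supported off $A$, such that
\[
\tilde\gamma=\gamma+\sum_\alpha V_\alpha\otimes V_\alpha
\]
is positive definite everywhere.

Passing from $(\gamma,m)$ to $(\tilde\gamma,m)$ adds a positive semidefinite matrix to the matrix in \eqref{norm}, so no mass decreases. At almost every point of $S$, the covectors $\eta_i$ belonging to the tangent plane annihilate all $V_\alpha$, so the mass of $S$ in any set is unchanged. Hence \eqref{min} persists.
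\end{proof}

A \emph{wall} of a gauge is a properly embedded smooth hypersurface $W\subset M$ whose conormal covectors are $\gamma$-null.

\begin{lem}\label{wall}
Let $W$ be a wall and let $S$ be a cycle with $\|S\|(W)=0$. If $S$ minimizes in $M\setminus W$, then it minimizes in $M$.
\end{lem}

\begin{proof}
Fix a complete Riemannian metric $g_0$ with mass $\M_0$, normalize $m=\mathrm{vol}_{g_0}$, and let $u$ be the $g_0$-distance to $W$. Let $P$ be an integral current supported in a compact set $A$, and put $T=S+\partial P$. For almost every $\delta>0$, the current $P_\delta=P\res\{u>\delta\}$ is integral and
\[
S+\partial P_\delta=S\res\{u\le\delta\}+T\res\{u>\delta\}-R_\delta,
\]
where $R_\delta$ is the slice of $P$ in $\{u=\delta\}$. Applying \eqref{min} in $M\setminus W$ to $P_\delta$ and $A\cap\{u\ge\delta\}$ gives
\begin{equation}\label{cut}
\M\big(S\res(A\cap\{u>\delta\})\big)\le\M(T\res A)+\M(R_\delta).
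\end{equation}

Near $W$, the function $u$ is locally the absolute value of a smooth signed distance. So $\gamma(du,du)$ extends to a smooth nonnegative function near $W$ that vanishes on $W$, and it is $O(u^2)$ on $A$. The tangent planes of $R_\delta$ are annihilated by $du$. Take a $g_0$-orthonormal basis of their annihilator that begins with $du$. Hadamard's inequality in \eqref{norm} then gives $\M(R_\delta)\le K\delta\,\M_0(R_\delta)$ for small $\delta$, with $K$ independent of $\delta$.

Since $\int_0^\infty\M_0(R_\delta)\,d\delta\le\M_0(P)<\infty$, we have $\delta\,\M_0(R_\delta)\to0$ along some sequence $\delta\to0$ for which \eqref{cut} holds. In the limit we get $\M(S\res A)\le\M(T\res A)$.
\end{proof}

\section{Strata of Locally Conical Cycles}\label{s3}

We use two standard facts, cf.\ \cite[4.3.14, 4.3.15]{F}. The radial field is tangent to every cone. A cycle in $I\times Y$ to which the coordinate field of the interval $I$ is tangent has the form $\cur I\times L$, with $L$ a cycle in $Y$. We also need the following result.

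\begin{thm}[{\cite[Proposition 2.7]{BLM}}]\label{euler}
Let $Z$ be a closed submanifold of a manifold $Y$, with normal bundle $\nu$. Let $V$ be a complete vector field on $Y$ that vanishes on $Z$ and whose linearization along $Z$ induces the identity on $\nu$. Then there is an open embedding of the total space $\nu$ into $Y$, equal to the identity on $Z$, which takes the Euler field of $\nu$ to $V$.
\end{thm}

\begin{lem}\label{product}
Let $L$ be a cycle in $Y$ and $I$ an open interval. Then $\cT_{(t,p)}(\cur I\times L)=\R\oplus\cT_p(L)$. Moreover $\cur I\times L$ is locally conical if and only if $L$ is.
\end{lem}

\begin{proof}
Write a vector field on $I\times Y$ as $a\partial_t+V_t$, where $V_t$ is a vector field on $Y$. It is tangent to $\cur I\times L$ if and only if $V_t\wedge L=0$ for almost every $t$, and hence by continuity for every $t$. This proves the first claim.

If $L$ is locally conical, product charts show that $\cur I\times L$ is. Conversely, let $a\partial_t+V_t$ be the radial field of a conical chart centered at $(t_0,p)$. Then $V_{t_0}$ is tangent to $L$, vanishes at $p$, and has the identity as its linearization. After a cutoff, Theorem \ref{euler} with $Z=\{p\}$ gives a chart whose radial field is tangent to $L$. In this chart $L$ is a cone.
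\end{proof}

For a nonzero locally conical cycle $L$, put
\[
d(L)=\min\{\dim\cT_p(L):p\in\spt L\}.
\]

\begin{lem}\label{stratum}
Let $L\ne0$ be a locally conical $(k-1)$-cycle in a closed manifold $Y$. Put $d=d(L)$ and $Z=\{p\in\spt L:\dim\cT_p=d\}$.
\begin{enumerate}
\item $Z$ is a closed submanifold of dimension $d$, and $\cT_p=T_pZ$ for $p\in Z$.
\item The total space of the normal bundle $\nu$ of $Z$ embeds as an open neighborhood of $Z$ in $Y$ so that its Euler field is tangent to $L$.
\item $d\le k-1$, and if $d=k-1$ then $\sing L=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a chart centered at $p\in\spt L$ in which $L$ agrees with a cone $K$. Let $F$ be the space of constant vector fields tangent to $K$. If $V$ is tangent to $K$ near $0$, then by dilation invariance so is $x\mapsto V(sx)$, on a ball that exhausts the space as $s\to0$. In the limit, $V(0)\in F$. Hence $\cT_p=F$.

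Choose linear coordinates $(z,y)$ with $F=\{y=0\}$. Translations along $F$ preserve $K$, so $F\subset\spt K$ and $\cT_q=F$ for $q\in F$. The radial field and the fields $\partial_{z^i}$ are tangent to $K$, and therefore so is $y\cdot\partial_y$. It follows that $\dim\cT_q>\dim F$ for $q\notin F$.

Thus $Z$ coincides with $F$ near each $p\in Z$. It is closed because $\dim\cT_q$ is lower semicontinuous. This proves (1).

For (2), combine the fields $y\cdot\partial_y$ of charts covering $Z$, and the zero field on $Y\setminus Z$, by a partition of unity. The result is tangent to $L$ and satisfies the hypotheses of Theorem \ref{euler}. (Euler-like fields are patched in this way in \cite{Zi}.)

Tangent fields that are independent at $p\in\spt L$ are independent near $p$, and lie in the tangent planes of $L$ on a set of positive measure. So $\dim\cT_p\le k-1$ on $\spt L$. If $d=k-1$, then $\spt L=Z$, and (3) follows from the constancy theorem.
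\end{proof}

\section{Reduction of $(\star)$ to Compact Singular Sets}\label{s4}

Here and in \S\ref{s5} we use the function
\[
\lambda(\e)=e^{-1/\e^2},\qquad\lambda(0)=0.
\]
It is smooth and even, and vanishes to infinite order at $0$. In formulas on a vector bundle $\nu\to Z$, the letter $z$ denotes local coordinates on $Z$, and $x$ or $y$ denotes linear coordinates on the fibers.

\begin{proof}[Proof of Theorem \ref{close}]
\textbf{Step 1: a collar.} Choose a smooth proper function $h:M\to[0,\infty)$. Choose numbers $b>b'$, both larger than the values of $h$ on $A\cup\sing S$, such that $b$ is a regular value of $h$ and of its restriction to the regular part of $\spt S$. The flow of a tangent field $V$ with $dh(V)=1$ identifies a neighborhood of $Y=\{h=b\}$ with $I\times Y$. Here $I=(-\delta,\delta)$, the first coordinate is $t=h-b$, and $S=\cur I\times L$. The support $Z$ of $L$ is a smooth closed submanifold of $Y$, possibly empty.

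Embed the normal bundle $\nu$ of $Z$, which has rank $c$, as a tubular neighborhood in $Y$. Give $\nu$ a fiber metric and use orthonormal fiber coordinates. On $I\times\nu$ write the gauge of $M$ as $(\gamma,\rho\,|dt\,dz\,dx|)$. We may assume that
\begin{equation}\label{normal}
\gamma(dx^i,dx^j)=\delta^{ij}\quad\text{along }\{x=0\},\qquad\rho(t,z,0)=\rho(0,z,0).
\end{equation}
To get the first identity, apply the bundle automorphism $\big(\gamma(dx^i,dx^j)(t,z,0)\big)^{-1/2}$ to $x$. To get the second, then replace $t$ by $\int_0^t\rho(s,z,0)\rho(0,z,0)^{-1}ds$ and decrease $\delta$. These changes preserve the sign of $t$ and the description of $S$.

\textbf{Step 2: doubling.} Let $M_+$ and $M_-$ be two copies of $\{h<b\}$, with copies $S_\pm$ of $S$, and let $\cA=I\times\nu$. Form $M'$ from $M_+\sqcup M_-\sqcup\cA$ by identifying the point $(\e,z,y)\in\cA$, for $\pm\e>0$, with
\[
(t,z,x)=(-|\e|,\,z,\,\lambda(\e)y)\in M_\pm .
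\]
Points with small $|\e|$ avoid any given compact subset of $M_\pm$, so $M'$ is a Hausdorff manifold. The complement of the hypersurface $W=\{\e=0\}$ is $M_+\sqcup M_-$. In $\cA$, the current $S'=S_+-S_-$ equals $-\cur I\times L$. Hence $S'$ is a cycle with compact support in $M'$, it is smooth along $W$, and $\|S'\|(W)=0$.

For $\pm\e>0$ we have
\[
\lambda\partial_t=\mp(\lambda\partial_\e-\lambda'\,y\cdot\partial_y),\qquad
\lambda\partial_{x^i}=\partial_{y^i},\qquad
|dt\,dz\,dx|=\lambda^c\,|d\e\,dz\,dy|,
\]
and $\partial_z$ is unchanged. By \eqref{equiv} with $f=\lambda$, the gauge of $M_\pm$ is represented by
\[
\big(\lambda^2\gamma,\ \rho(-|\e|,z,\lambda y)\,|d\e\,dz\,dy|\big).
\]
By \eqref{normal}, this pair differs from $\big(\sum_i\partial_{y^i}\otimes\partial_{y^i},\ \rho(0,z,0)|d\e\,dz\,dy|\big)$ by terms that are smooth up to $W$ from each side and vanish there to infinite order. So the gauge extends smoothly to $M'$, and $W$ is a wall. The extended gauge is admissible, because it is positive definite off $W$, and at a point of $W\cap\spt S'$ the annihilator of $\cT_p$ is spanned by the $dy^i$.

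By Lemma \ref{wall}, $S'$ minimizes in $M'$. By Lemma \ref{restore}, it is area-minimizing for a smooth metric $g'$ on $M'$ that equals the original metric on $\{h\le b'\}\subset M_+$.

\textbf{Step 3: a closed manifold.} Let $B$ be the union of $\spt S'$ and $\{h\le b'\}\subset M_+$. Let $D\subset M'$ be a compact domain with smooth boundary that contains $B$ in its interior. Let $X$ be the double of $D$, regard $D$ as one half of $X$, and let $\pi:X\to D$ be the folding map.

Choose a smooth metric $g_1$ on $X$ that equals $g'$ on a neighborhood $O$ of $B$ in the interior of $D$. There is $K\ge1$ with $\pi^*g'\le Kg_1$ on both halves. Put $g=\varphi g_1$, where $\varphi\ge1$ is smooth, equals $1$ near $B$, and equals $K$ outside $O$. Then $\pi:(X,g)\to(M',g')$ is $1$-Lipschitz. For every integral $(k+1)$-current $P$ in $X$,
\[
\M_g(S'+\partial P)\ge\M_{g'}(S'+\partial\pi_\#P)\ge\M_{g'}(S')=\M_g(S').
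\]
So $S'$ is homologically area-minimizing in $(X,g)$.
\end{proof}

\begin{rem}
Taking $M=\R^N$ and $A$ the closed unit ball, we obtain the first assertion of Theorem \ref{main} for regular cones, with at most two singular points in $S$.
\end{rem}

\section{Doubling along a Horn}\label{s5}

For the induction we need a class of spaces that contains $(\R^N,C)$ and is preserved by the doubling.

\begin{defn}\label{model}
A \emph{model} consists of an $N$-manifold $M$, a $k$-cycle $S$, and an admissible gauge for which $S$ minimizes, together with an end of the following kind. There are a continuous proper function $h:M\to[0,\infty)$, a number $a>0$ and a closed manifold $Y$ such that $E=\{h>a\}$ is diffeomorphic to $(a,\infty)\times Y$ with first coordinate $h$, and on $E$:
\begin{enumerate}
\item $S=\cur{(a,\infty)}\times L$, where $L\ne0$ is a locally conical cycle in $Y$;
\item the gauge is represented by $(\gamma,|dh|\,m_Y)$, where $m_Y$ is a density on $Y$ and $\gamma$ is invariant under the dilations $h\mapsto sh$.
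\end{enumerate}
We call $L$ the \emph{link} of the model.
\end{defn}

If (2) holds for one positive density $m_Y$, then by \eqref{equiv} it holds for all.

\begin{prop}\label{horn}
Let $M$ be a model whose link has $d(L)\le k-2$. Then there is a model $M'$ whose link has $d(L')>d(L)$, and which contains $M$ as an open subset with the same cycle and the same gauge.
\end{prop}

\begin{proof}
Take $d$, $Z$ and $\nu\subset Y$ from Lemma \ref{stratum}, and give $\nu$ a fiber metric. Put $n=k-1-d\ge1$, so that $\nu$ has rank $n+c$. Define
\[
H(\e)=|\e|^3\lambda(\e)^{-n},\qquad\e\ne0.
\]
Then
\begin{equation}\label{H}
\frac{H'}{H}=-\frac{2n-3\e^2}{\e^3},\qquad |H'|=(2n-3\e^2)\,\lambda^{-n}\quad\text{for }\e^2<\tfrac13 .
\end{equation}
Fix $\e_0>0$ with $\e_0^2<\frac13$ and $H(\e_0)>\max\{a,1\}$, and let $I=(-\e_0,\e_0)$. The function $H$ maps each component of $I\setminus\{0\}$ diffeomorphically onto $(H(\e_0),\infty)$.

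\textbf{Step 1: the manifold and the cycle.} Let $M_\pm$ be two copies of $M$, with cycles $S_\pm$ and ends $E_\pm$, and let $\cA=I\times\nu$. Form $M'$ from $M_+\sqcup M_-\sqcup\cA$ by identifying $(\e,z,y)\in\cA$, for $\pm\e>0$, with
\begin{equation}\label{glue}
(h,z,x)=\big(H(\e),\,z,\,\lambda(\e)y\big)\in E_\pm .
\end{equation}
Since $h$ is continuous on $M$ and $H(\e)\to\infty$ as $\e\to0$, the result is a Hausdorff manifold. The complement of $W=\{\e=0\}$ is $M_+\sqcup M_-$.

For $\e\neq 0$, the map $(\e,z,y)\mapsto(\e,z,\lambda(\e)y)$ is the time-one flow of $\log\lambda(\e)\;y\cdot\partial_y$. This field is tangent to $\cur I\times L$ by Lemma \ref{stratum}(2), so the map preserves that current. Also, $H$ decreases for $\e>0$ and increases for $\e<0$. Therefore $S'=S_+-S_-$ satisfies
\begin{equation}\label{Sprime}
S'=-\cur I\times(L\res\nu)\quad\text{in }\cA .
\end{equation}
So $S'$ is a cycle in $M'$, and $\|S'\|(W)=0$.

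\textbf{Step 2: the gauge.} By Definition \ref{model}(2), on $(a,\infty)\times\nu$ we can write locally
\[
\gamma=\sum a^{\alpha\beta}(z,x)\,e_\alpha\otimes e_\beta,\qquad m=\rho(z,x)\,|dh\,dz\,dx|,
\]
where $(e_\alpha)$ is the frame $(h\partial_h,\partial_z,\partial_x)$, and the smooth coefficients do not depend on $h$. From \eqref{H}, \eqref{glue} and $\lambda'/\lambda=2\e^{-3}$ we get, in the coordinates of $\cA$,
\begin{equation}\label{frame}
(\lambda e_\alpha)=\left(\lambda\,\frac{2\,y\cdot\partial_y-\e^3\partial_\e}{2n-3\e^2},\ \ \lambda\partial_z,\ \ \partial_y\right)
\end{equation}
and
\[
m=\rho\,|H'|\,\lambda^{n+c}\,|d\e\,dz\,dy|=\lambda^c\,(2n-3\e^2)\,\rho(z,\lambda y)\,|d\e\,dz\,dy| .
\]
The function $H$ was chosen to produce the power $\lambda^c$ here. By \eqref{equiv} with $f=\lambda$, the gauge is represented on $\cA\setminus W$ by
\begin{align*}
\gamma'&=\sum a^{\alpha\beta}(z,\lambda y)\,(\lambda e_\alpha)\otimes(\lambda e_\beta),\\
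m'&=(2n-3\e^2)\,\rho(z,\lambda y)\,|d\e\,dz\,dy| .
\end{align*}
Both are smooth across $W$, and $m'$ is positive. So the gauge extends to $M'$. On $W$ we have
\begin{equation}\label{onwall}
\gamma'=\sum_{i,j}a^{ij}(z)\,\partial_{y^i}\otimes\partial_{y^j},\qquad a^{ij}(z)=\gamma(dx^i,dx^j)\big|_{(h,z,0)} .
\end{equation}
In particular $W$ is a wall, and $S'$ minimizes in $M'$ by Lemma \ref{wall}.

\textbf{Step 3: admissibility.} Only points $q=(0,z,y)\in W$ need to be checked. By Lemmas \ref{product} and \ref{stratum}(1), the $dx^i$ span the annihilator of $\cT_{(h,z,0)}(S)$. Since the gauge of $M$ is admissible, the matrix $(a^{ij}(z))$ is positive definite. By \eqref{onwall}, a $\gamma'$-null covector $\zeta$ at $q$ therefore annihilates all $\partial_{y^i}$.

By \eqref{Sprime}, $\cT_q(S')=\R\partial_\e\oplus\cT_{(z,y)}(L)$. The space $\cT_{(z,y)}(L)$ projects onto $T_zZ$. Indeed, this holds at $y=0$, hence for small $y$ by continuity of tangent fields, and hence for all $y$ because scaling the fibers preserves $L$. So $\cT_q(S')$ and the $\partial_{y^i}$ together span $T_qM'$. If $\zeta$ also annihilates $\cT_q(S')$, then $\zeta=0$.

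\textbf{Step 4: the new link.} Let $\nu_1$ be the unit sphere bundle of $\nu$, and let $\cB=I\times\nu_1$. Form $Y'$ from two copies $(Y\setminus Z)_\pm$ and $\cB$ by identifying $(\eta,\omega)\in\cB$, for $\pm\eta>0$, with $\lambda(\eta)\omega\in(Y\setminus Z)_\pm$. This is a closed manifold, homeomorphic to the double of the complement of an open disc bundle around $Z$.

Let $L'$ be $L$ on $(Y\setminus Z)_+$ and $-L$ on $(Y\setminus Z)_-$. In polar coordinates on $\nu\setminus Z$ we have $L=\cur{(0,\infty)}\times\Lambda$ for a cycle $\Lambda$ in $\nu_1$. Hence $L'=\cur I\times\Lambda$ in $\cB$, and $L'$ is a cycle in $Y'$. It is nonzero because $\dim Z<k-1$. Translation in $\eta$ shows that near each point of its support, $L'$ is diffeomorphic to $\pm L$ near a point of $\spt L\setminus Z$. So $L'$ is locally conical and $d(L')>d$.

\textbf{Step 5: the new end.} Choose a smooth function $H_0\ge1$ on $Y\setminus Z$ with $H_0(\lambda(\eta)\omega)=H(\eta)$ for $0<\eta<\e_0$ and $\omega\in\nu_1$. Put $H_0=\infty$ on $Z$. Define
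\[
h'=h/H_0\ \text{ on }E_\pm,\qquad h'=|y|^n\ \text{ on }W .
\]
Define a map $\sigma$ from $\{h'>0\}$ to $Y'$ as follows. On $E_\pm$ it is the projection to $(Y\setminus Z)_\pm$, and on $W$ it sends $y$ to $(0,y/|y|)\in\cB$.

Near $W$, for $y\ne0$ and $\e\neq0$, we have $\sigma=(\eta,\omega)$ with $\lambda(\eta)=\lambda(\e)|y|$ and $h'=H(\e)/H(\eta)$. Solving gives
\begin{equation}\label{transition}
\eta=\e\,(1-\e^2\log|y|)^{-1/2},\qquad\omega=\frac y{|y|},\qquad h'=|y|^n(1-\e^2\log|y|)^{3/2}.
\end{equation}
These formulas also hold at $\e=0$. They show that $h'$ is continuous along $W$, including at $y=0$, and that $(h',\sigma)$ is a local diffeomorphism at the points of $W$ with $y\ne0$. It is clearly a local diffeomorphism off $W$. Since $H_0\ge1$, it maps $E'=\{h'>a\}$ bijectively, and hence diffeomorphically, onto $(a,\infty)\times Y'$.

Let $\hat h$ equal $h'$ on $E'$ and $a$ elsewhere. It is continuous on $M'$, because $h'\le h$ on $E_\pm$. We show that it is proper. Let $b>\max\{a,1\}$, and choose $\e_1\in(0,\e_0)$ so small that $H_0\ge H(\e_1)/b$ holds only at points of $\nu$ with $|x|<\lambda(\e_0)$. Consider a point with $\hat h\le b$.
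\begin{itemize}
\item If it lies in $M_\pm$ and $h\le H(\e_1)$, it belongs to a fixed compact set.
\item If it lies in $W$, then $|y|^n\le b$.
\item Otherwise $H_0\ge h/b>H(\e_1)/b$, so it is a point $(\e,z,y)\in\cA$ with $0<|\e|<\e_1$ and $\lambda(\e)|y|<\lambda(\e_0)$. As a function of $\ell=\e^{-2}\ge3$, the logarithm $\log H=n\ell-\frac32\log\ell$ has derivative at least $\frac12$. If $|y|\ge1$, then $\e^{-2}-\eta^{-2}=\log|y|$ gives $h'\ge|y|^{1/2}$. Hence $|y|\le b^2$.
\end{itemize}
In the last two cases the point lies in the compact set $\{|\e|\le\e_1,\ |y|\le b^2\}$. So $\hat h$ is proper.

It remains to check (1) and (2) of Definition \ref{model} on $E'$. Off $W$, the coordinates $(h',\sigma)$ differ from the old ones by the time-one flow of $-(\log H_0)\,h\partial_h$, which is tangent to $\cur{(0,\infty)}\times L$. So $S'=\cur{(a,\infty)}\times L'$ off $W$, and neither side has mass on $W$. This is (1).

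For (2), represent the gauge by $(\tilde\gamma,|dh'|\,m_{Y'})$, with $m_{Y'}$ any positive density on $Y'$. Off $W$, the dilations of $h'$ are the dilations of $h$, and $\tilde\gamma=f^2\gamma$ with $f$ a function of $\sigma$ alone. So $\tilde\gamma$ is invariant under dilations off $W$, and by continuity on all of $E'$. Thus $M'$ is a model with link $L'$, and it contains $M=M_+$.
\end{proof}

\section{Realization of Locally Conical Cones}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r$ be the distance to the origin in $\R^N$, put $h=r^k/k$, and let $(\gamma_0,m_0)$ be the inverse metric and the volume density of the unit sphere. By \eqref{equiv} with $f=r$, the Euclidean gauge away from the origin is
\[
\big(\partial_r\otimes\partial_r+r^{-2}\gamma_0,\ r^{N-1}|dr|\,m_0\big)\sim\big(k^2\,h\partial_h\otimes h\partial_h+\gamma_0,\ |dh|\,m_0\big).
\]
It is positive definite, hence admissible. The link of $C$ is locally conical by Lemma \ref{product}. So $(\R^N,C)$ is a model.

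After at most $k-1$ applications of Proposition \ref{horn} we reach a model $(M,S)$ whose link has $d(L)=k-1$. It contains $(\R^N,C)$, with the Euclidean gauge, as an open subset. By Lemma \ref{stratum}(3) the link is smooth, so $\sing S$ lies in the compact set $\{h\le a\}$ of this model.

Let $A$ be the closed unit ball of this copy of $\R^N$. By Lemma \ref{restore}, $S$ is area-minimizing for a smooth Riemannian metric on $M$ that is Euclidean near $A$. Theorem \ref{close} now yields the closed manifold $X$ and the required cycle, which we again call $S$.

Finally, suppose that $C$ is mass-minimizing. Then $jC$ is area-minimizing for every integer $j\ge1$. The cycles $jC$ all have the same support and the same tangent fields, so every choice made in constructing $X$ and its metric serves for all $j$ at once. Thus $jS$ is homologically area-minimizing in $X$ for every $j$. By \cite[5.8]{F2}, the least mass of a real cycle homologous to $S$ is the limit, as $j\to\infty$, of $1/j$ times the least mass of an integral cycle homologous to $jS$. This limit is $\M(S)$.
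\end{proof}

\begin{rem}\label{modp}
Apart from the last paragraph above, the only operations on currents that we used are slicing, push-forward and products with intervals, together with the homotopy formula and the constancy theorem. The same proofs therefore give Theorem \ref{close} and the first assertion of Theorem \ref{main} for flat chains modulo any integer $p\ge2$.
\end{rem}

\begin{rem}\label{open}
Local conicality is used to obtain the product structure \eqref{Sprime}, which supplies the tangent fields needed in Step 3 of Proposition \ref{horn}. For an arbitrary link the gauge still extends across $W$. But the cycle is then a family of magnifications of $L$, the field $\partial_\e$ need not be tangent to it, and we cannot remove the degeneracy.

The hypothesis is not necessary for $(\star)$. The complex cone over a cuspidal cubic is not locally conical, yet like every complex cone it is realized by its projective closure. For a general cone, Theorem \ref{close} reduces $(\star)$ to finding an area-minimizing cycle with compact singular set that has the given tangent cone. We leave this case open.
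\end{rem}

\begin{thebibliography}{Liu26}

\bibitem[BLM]{BLM} H. Bursztyn, H. Lima and E. Meinrenken, \emph{Splitting theorems for Poisson and related structures}, J. Reine Angew. Math. \textbf{754} (2019), 281--312.

\bibitem[CJX]{CJX} H. Cui, X. Jiao and X. Xu, \emph{On area-minimizing Pfaffian varieties}, 2024.

\bibitem[CJZ]{CJZ} H. Cui, X. Jiao and H. Zhu, \emph{Real determinantal and Segre varieties: stability and area minimization}, arXiv:2611.23980.

\bibitem[F69]{F} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[F74]{F2} H. Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. \textbf{24} (1974), 351--407.

\bibitem[HL]{HL} R. Harvey and H. B. Lawson, Jr., \emph{Calibrated foliations}, Amer. J. Math. \textbf{104} (1982), 607--633.

\bibitem[KL]{KL} M. Kerckhove and G. Lawlor, \emph{A family of stratified area-minimizing cones}, Duke Math. J. \textbf{96} (1999), 401--424.

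\bibitem[Law]{Law} G. Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. \textbf{91} (1991), no.~446.

\bibitem[Liu24]{Liu24} Z. Liu, \emph{Every finite graph arises as the singular set of a compact 3-D calibrated area minimizing surface}, Comm. Pure Appl. Math. (2024).

\bibitem[Liu26]{Liu26} Z. Liu, \emph{Area-minimizing submanifolds are not generically smooth, except for geodesics, minimal surfaces, and minimal hypersurfaces}, arXiv:2607.24735.

\bibitem[S99]{S99} N. Smale, \emph{Singular homologically area minimizing surfaces of codimension one in Riemannian manifolds}, Invent. Math. \textbf{135} (1999), 145--183.

\bibitem[S00]{S00} N. Smale, \emph{A construction of homologically area minimizing hypersurfaces with higher dimensional singular sets}, Trans. Amer. Math. Soc. \textbf{352} (2000), 2319--2330.

\bibitem[Z17]{Z17} Y. Zhang, \emph{On extending calibration pairs}, Adv. Math. \textbf{308} (2017), 645--670.

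\bibitem[Z18]{Z18} Y. Zhang, \emph{On realization of tangent cones of homologically area-minimizing compact singular submanifolds}, J. Differential Geom. \textbf{109} (2018), 177--188; arXiv:1502.03004.

\bibitem[Zi]{Zi} Y. Zimhony, \emph{Commutative control data for smoothly locally trivial stratified spaces}, arXiv:2310.19371.

\end{thebibliography}

\end{document}
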